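\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\D{\mathcal{D}}
\newcommand\Sch{\mathcal{S}}
\newcommand\co{\operatorname{co}}
\newcommand\ad{\operatorname{ad}}
\newcommand\supp{\operatorname{supp}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\title{Supports and bounds in Dunkl analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the geometric Paley--Wiener theorem for the Dunkl transform
for all finite reflection groups and all regular complex multiplicities.
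This contains de Jeu's conjecture.
For nonnegative multiplicities, we then locate the support of Dunkl translations,
inside the Horn polytopes if the group is crystallographic.
Finally we show that, for every reflection group, these translations
are given by uniformly bounded measures,
and are therefore bounded on $L^p$ for all $1\le p\le\infty$.
\end{abstract}

\maketitle

\section{Introduction}

To a finite reflection group $G$ and a multiplicity function $k$,
Dunkl theory attaches a deformation of the Fourier transform on $\R^N$
and of the translations (see the survey \cite{A}).
We take up the three questions studied by Amri, Anker and Sifi in \cite{AAS}.

De Jeu conjectured \cite[Conjecture 4.1]{J2} that, for $\Re k\ge0$,
the Paley--Wiener theorem holds for every $G$--invariant compact convex set.
He proved this for balls, for positive integer multiplicities,
and for Weyl groups and intersections of convex hulls of orbits;
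he also rejected a proof proposed by Trim\`eche \cite{J3}.
The main theorem of \cite{AAS} covers Weyl groups, $k\ge0$
and invariant compact convex neighborhoods of the origin.
The noncrystallographic case is Problem 3.14 in \cite{A}.
In Section \ref{PW} we prove the full conjecture,
and we extend it to every complex $k$ at which the Dunkl kernel has no pole.

The other two results concern, for $k\ge0$,
the distributions $\gamma_{x,y}$ defined by the generalized translations.
In \cite{AAS}, their support is confined to a spherical shell
and, for Weyl groups, to a region cut out by three dominance inequalities.
A related support theorem, in terms of orbits of balls,
is due to Dziuba\'nski and Hejna \cite{DH}.
In Section \ref{support} we extend the dominance inequalities to all $G$,
and we show for Weyl groups that the support obeys all Horn inequalities.

R\"osler conjectured that $\gamma_{x,y}$ is a measure
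(see \cite{R2} and \cite[Section 1]{AAS}).
Uniform $L^p$ bounds for translations are known when $p=2$,
when $G=\mathbb Z_2^N$ \cite{R1,TX,AAS}, and on radial functions \cite{TX,GIT}.
The general case is a well--known open problem, stated for instance in \cite{GIT}.
In Section \ref{bounds} we prove that $\gamma_{x,y}$ is a measure
whose total variation is bounded independently of $x$ and $y$, for all $G$ and all $k\ge0$.

The first result rests on an energy estimate,
a method applied to the Dunkl wave equation by Ben Sa\"{\i}d and {\O}rsted \cite{BO}.
The other two are proved by induction over parabolic subgroups.
Such an induction was used by Clerc and by Langen to bound spherical functions
and the Dunkl kernel (see \cite{L}),
and an integration by parts related to our Lemma \ref{kernel}
appears in \cite[Section 4]{JJLW}.

\section{Background}

We collect here the facts that we use; see \cite{J1,J2,A}.
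Let $R\subset\R^N$ be a reduced root system consisting of unit vectors,
and $G$ the group generated by the reflections
$\sigma_\alpha x=x-2\la\alpha,x\ra\alpha$.
We call $G$ crystallographic if it is a Weyl group.
Fix a positive subsystem $R^+$, with closed chamber $\overline{\Gamma_+}$.
Write $x_+$ for the point of $Gx$ in $\overline{\Gamma_+}$, and $C^x=\co(Gx)$.
A point is regular if it is orthogonal to no root.
Given a $G$--invariant function $k:R\to\C$, the Dunkl operators are
$$
T_\eta f(x)=\partial_\eta f(x)+\sum_{\alpha\in R^+}k(\alpha)\la\alpha,\eta\ra\,
\frac{f(x)-f(\sigma_\alpha x)}{\la\alpha,x\ra}\,.
$$

The multiplicity $k$ is called \emph{regular}
if the constants are the only polynomials killed by all $T_\eta$.
This is the case when $\Re k\ge0$.
The Dunkl kernel $E(\xi,x)=E_k(\xi,x)$ solves
$T_\eta E(\xi,\cdot)=\la\xi,\eta\ra E(\xi,\cdot)$, $E(\xi,0)=1$.
By a theorem of Opdam (\cite{O}, \cite[Theorem 2.1]{J2}),
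it is meromorphic in $(k,\xi,x)$, with poles exactly at the nonregular $k$.
In particular the regular multiplicities form a connected open set.
One has $E(\xi,x)=E(x,\xi)=E(g\xi,gx)$ for $g\in G$,
and $E(t\xi,x)=E(\xi,tx)$ for $t\in\C$.
We write $e_x(\xi)=E(ix,\xi)$.

Let $\Re k\ge0$. Set $w_k(x)=w(x)=\prod_{\alpha\in R^+}|\la\alpha,x\ra|^{2k(\alpha)}$,
$dw=w(x)\,dx$ and $c_k=c=\int e^{-|x|^2/2}dw$.
Then $c\ne0$ and the $T_\eta$ are antisymmetric with respect to $dw$.
The Dunkl transform
$$
\D f(\xi)=\frac1c\int_{\R^N}f(x)\,E(-i\xi,x)\,dw(x)
$$
is an automorphism of the Schwartz space $\Sch=\Sch(\R^N)$, and
\begin{equation}\label{inversion}
\D^2f(x)=f(-x),\qquad \D(T_\eta f)(\xi)=i\la\eta,\xi\ra\,\D f(\xi).
\end{equation}

Assume now $k\ge0$. Then $\D$ is unitary on $L^2(dw)$ and, by R\"osler's theorem \cite{R3},
\begin{equation}\label{mu}
e_x(\xi)=\int e^{i\la v,\xi\ra}\,d\mu_x(v)
\end{equation}
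for a probability measure $\mu_x$ on $C^x$. Set
$$
|k|=\sum_{\alpha\in R^+}k(\alpha),\qquad
W(x)=\prod_{\alpha\in R^+}(1+|\la\alpha,x\ra|)^{k(\alpha)} .
$$
The function $W$ is $G$--invariant and satisfies $W\ge1$, $w\le W^2$ and
\begin{equation}\label{moderate}
W(x')\le W(x)\,(1+d(x',Gx))^{|k|},
\end{equation}
where $d$ is the Euclidean distance.
As $W(x)^2$ is comparable to the $dw$--volume of $B(x,1)$,
the heat kernel estimate \cite[(3.6)]{DH} says that, for every bounded set $\Omega$,
\begin{equation}\label{heat}
\Bigl(\int_\Omega|e_x|^2\,dw\Bigr)^{1/2}\lesssim W(x)^{-1}\qquad\forall\,x\in\R^N .
\end{equation}

The translations $\tau_x$ and the distributions $\gamma_{x,y}$ are defined, for $f\in\Sch$, by
$$
\tau_xf(y)=\la\gamma_{x,y},f\ra=\frac1c\int \D f\;e_x\,e_y\,dw .
$$
This expression is symmetric and continuous in $(x,y)$.
If $R$ is empty, then $\gamma_{x,y}=\delta_{x+y}$.
In general $\gamma_{x,y}$ is the tensor product of the corresponding distributions
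on the spans of the irreducible components of $R$ and on $R^\perp$.
It does not change if we discard the roots with $k(\alpha)=0$.
For $a\in\Sch$, let
$$
\gamma_a(x,y,z)=\frac1{c^2}\int a\,e_x\,e_y\,e_{-z}\,dw .
$$
Then, for $f\in\Sch$ and $\lambda>0$,
\begin{gather}
\int f(z)\,\gamma_a(x,y,z)\,dw(z)=\la\gamma_{x,y},\D^{-1}(a\,\D f)\ra,\label{piece}\\
\gamma_{a(\cdot/\lambda)}(x,y,z)=\lambda^{N+2|k|}\,\gamma_a(\lambda x,\lambda y,\lambda z),
\qquad \supp\gamma_{\lambda x,\lambda y}=\lambda\supp\gamma_{x,y}.\label{scaling}
\end{gather}

\section{A geometric Paley--Wiener theorem for all reflection groups}\label{PW}

We need two preparations. The first is finite propagation speed
for the equation $\partial_tu=T_vu$. For $k\ge0$ and $v\in\R^N$, define $U_v$ on $\Sch$ by
$\D(U_vf)(\xi)=e^{i\la v,\xi\ra}\D f(\xi)$.

\begin{lemma}\label{propagation}
Let $k\ge0$. If $f\in\Sch$ is supported in a closed $G$--invariant set $F\neq\emptyset$,
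then $U_vf$ is supported in $F-C^v$.
\end{lemma}

\begin{proof}
For $t\ge0$, let $u(t)=U_{tv}f$ and $\psi(t,x)=d(x,F-tC^v)$.
The function $\psi$ is Lipschitz, and $G$--invariant in $x$.
Since $F-tC^v-sv\subset F-(t+s)C^v$, we have
$\psi(t+s,x-sv)\le\psi(t,x)$ for $s\ge0$.
Mollify $\psi$ with a kernel which is radial in $x$ and one--sided in $t$.
We obtain smooth $G$--invariant functions $\psi_\varepsilon$, with bounded derivatives,
which tend uniformly to $\psi$ and satisfy $\partial_t\psi_\varepsilon\le\partial_v\psi_\varepsilon$.

By invariance,
$T_v(\psi_\varepsilon u)=\psi_\varepsilon T_vu+(\partial_v\psi_\varepsilon)u$.
As $\partial_tu=T_vu$ and $T_v$ is antisymmetric, it follows that
$$
\frac d{dt}\int\psi_\varepsilon|u|^2\,dw
=\int(\partial_t\psi_\varepsilon-\partial_v\psi_\varepsilon)\,|u|^2\,dw\le0 .
$$
Hence $\int\psi(1,\cdot)|U_vf|^2dw\le\int\psi(0,\cdot)|f|^2dw=0$.
\end{proof}

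The second preparation is the definition of $\D=\D_k$ for all regular $k$.
Part (i) below is known (see \cite{E}); we include a short proof by a shift of the parameter.

\begin{lemma}\label{continuation}
{\rm(i)} The tempered distribution $I_k(f)=c_k^{-1}\int f\,w_k\,dx$, defined for $\Re k\ge0$,
extends to an entire function of $k$ with values in $\Sch'$.

{\rm(ii)} For regular $k$, the formula $\D_kf(\xi)=I_k\bigl(f\,E_k(-i\xi,\cdot)\bigr)$
defines an automorphism of $\Sch$, which depends holomorphically on $k$
and satisfies \eqref{inversion}.
\end{lemma}

\begin{proof}
(i) Let $\pi(x)=\prod_{\alpha\in R^+}\la\alpha,x\ra$, and let $f^G$ be the average of $f$ over $G$.
The function $\pi(T)f^G$ is anti--invariant, hence divisible by $\pi$, and
$$
\Lambda_kf=(-1)^{|R^+|}\,\pi^{-1}\,\pi(T)f^G
$$
is a continuous operator on $\Sch$, polynomial in $k$.
For $\Re k\ge0$, antisymmetry gives $\int(\Lambda_kf)\,w_{k+1}dx=b(k)\int f\,w_k\,dx$,
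where $b(k)$ is the constant $\pi(T)\pi$.
If $f(x)=e^{-|x|^2/2}$, then $\pi(T)f/f$ is an anti--invariant polynomial
with leading term $(-1)^{|R^+|}\pi$, so that $\Lambda_kf=f$.
Thus $c_{k+1}=b(k)c_k$ and $I_k=I_{k+1}\circ\Lambda_k$.
Iterating this relation gives the continuation.

(ii) Let $k$ stay in a compact set of regular multiplicities.
For $x,\xi\in\C^N$, the functions $u_g(t)=E(\xi,tgx)$, $g\in G$, satisfy
$$
u_g'=\la gx,\xi\ra u_g-\frac1t\sum_{\alpha\in R^+}k(\alpha)(u_g-u_{\sigma_\alpha g}),
$$
as in \cite{J1}.
They are uniformly bounded at $t_0=(1+|x||\xi|)^{-1}$, by homogeneity and compactness.
Gronwall's inequality for $\sum_g|u_g|^2$ on $[t_0,1]$ yields, for some $A\ge0$,
$$
|E(\xi,x)|\lesssim(1+|x||\xi|)^A\,e^{\max_g\Re\la gx,\xi\ra}.
$$
By Cauchy's estimates on polydiscs of radii $(1+|\xi|)^{-1}$ in $x$
and $(1+|x|)^{-1}$ in $\xi$, we get for $x\in\R^N$ and $\xi\in\C^N$
\begin{equation}\label{growth}
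|\partial_x^\beta\partial_\xi^{\beta'}E(-i\xi,x)|\lesssim
(1+|x|)^{A+|\beta'|}(1+|\xi|)^{A+|\beta|}\,e^{\max_g\la gx,\Im\xi\ra}.
\end{equation}
The $I_k$ are bounded by a fixed Schwartz seminorm, of order $m$ say.
So $\D_kf$ is smooth on $\R^N$ and holomorphic in $k$,
and each of its derivatives is $O((1+|\xi|)^{A+m})$.
The second identity in \eqref{inversion} persists by analytic continuation.
Applying the last bound to $p(T)f$ for all polynomials $p$,
we see that $\D_k:\Sch\to\Sch$ is continuous, locally uniformly in $k$.
Hence $k\mapsto\D_kf\in\Sch$ is holomorphic,
and the first identity in \eqref{inversion} persists too.
\end{proof}

\begin{theorem}[Geometric Paley--Wiener theorem]\label{PWtheorem}
Let $G$ be any finite reflection group and $k$ any regular complex multiplicity.
Let $C\subset\R^N$ be a nonempty $G$--invariant compact convex set,
and $\chi(\xi)=\max_{x\in C}\la x,\xi\ra$.
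Then $\D$ maps the space of smooth functions supported in $C$
bijectively onto the space of entire functions $h$ on $\C^N$ such that
\begin{equation}\label{PWtype}
\sup_{\xi\in\C^N}(1+|\xi|)^M e^{-\chi(\Im\xi)}|h(\xi)|<\infty\qquad\forall\,M\in\mathbb N .
\end{equation}
\end{theorem}

\begin{proof}
Let $f$ be smooth and supported in $C$.
By \eqref{growth}, $\D f$ is entire and
$|\D f(\xi)|\lesssim(1+|\xi|)^{A+m}e^{\chi(\Im\xi)}$.
The same bound applies to $p(T)f$, which is also supported in $C$.
This gives \eqref{PWtype}. Injectivity follows from \eqref{inversion}.

Conversely, let $h$ satisfy \eqref{PWtype}.
By the classical theorem \cite[Theorem 7.3.1]{H},
$h(\xi)=\int\beta(v)e^{-i\la v,\xi\ra}dv$ with $\beta$ smooth and supported in $C$.
In particular $h\in\Sch$, and we must show that $\D^{-1}h$ vanishes outside $C$.

Assume first $k\ge0$.
Take $\varphi\in C_c^\infty(B(0,1))$ with $\D\varphi(0)=1$, and set
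$$
\varphi_\varepsilon=\varepsilon^{-N-2|k|}\varphi(\cdot/\varepsilon),\qquad
f_\varepsilon=\int\beta(v)\,U_{-v}\varphi_\varepsilon\,dv .
$$
Since $C^v\subset C$ for $v\in C$, Lemma \ref{propagation} shows that
$f_\varepsilon$ is supported in $C+\overline{B(0,\varepsilon)}$.
As $\D f_\varepsilon(\xi)=h(\xi)\,\D\varphi(\varepsilon\xi)$ tends to $h$ in $L^1(dw)$,
the functions $f_\varepsilon$ tend uniformly to $\D^{-1}h$, which is thus supported in $C$.

Finally fix $x\notin C$. The function $k\mapsto\D_k^{-1}h(x)=\D_kh(-x)$
is holomorphic on the connected set of regular multiplicities
and vanishes for $k\ge0$. Hence it vanishes identically.
\end{proof}

\section{A support theorem of Horn type}\label{support}

From now on $k\ge0$.
If $G$ is crystallographic, let $K$ be any compact connected Lie group
whose Lie algebra $\mathfrak k$ has $\R^N$ as a Cartan subalgebra, with Weyl group $G$.
We extend the inner product invariantly to $\mathfrak k$,
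denote the adjoint action by a dot, and set
$$
P(x,y)=\R^N\cap(K.x+K.y).
$$
For $G=S_N$, this is the set of spectra of sums of two Hermitian matrices
with spectra $x$ and $y$.
The triples $(x,y,z)$ with $z\in P(x,y)$ form a closed $G^3$--invariant cone,
whose intersection with $(\overline{\Gamma_+})^3$ is convex.
This is a form of Kirwan's convexity theorem; see \cite{BS}.

\begin{theorem}\label{supporttheorem}
{\rm(i)} For every $G$, the distribution $\gamma_{x,y}$ is supported in
$$(Gy+C^x)\cap(Gx+C^y).$$
{\rm(ii)} If $G$ is crystallographic, then $\gamma_{x,y}$ is supported in $P(x,y)$.
\end{theorem}

\begin{remark}
If $z$ lies in the set in {\rm(i)}, then $z\in C^x+C^y$, $y\in C^z+C^{-x}$ and $x\in C^z+C^{-y}$.
These are the three inequalities of \cite[Theorem 5.1\,(ii)]{AAS}, now for every $G$.

Part {\rm(ii)} is optimal among $G$--invariant bounds which depend only on the orbits $Gx$, $Gy$
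and not on $k$. Indeed, for $k=1$, the $G$--average of $E(\xi,x)$ is
$\int_Ke^{\la u.x,\xi\ra}du$ \cite[Section 6]{J2}.
Averaging $\gamma_{x,y}$ over $G$ in all three variables then gives
the law of the conjugacy class of $u.x+u'.y$, whose support is $P(x,y)$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{supporttheorem}\,{\rm(i)}]
By \eqref{mu}, $\tau_xf=\int U_vf\,d\mu_x(v)$.
By Lemma \ref{propagation}, this function is supported in $G\supp f-C^x$.
So it vanishes at $y$ if $f\in C_c^\infty$ is supported outside $Gy+C^x$.
Now exchange $x$ and $y$.
\end{proof}

For part (ii) and for the next section, we localize in frequency.
Fix $\xi_0\in\R^N$. Its stabilizer $H$ in $G$ is the reflection group of
$R_H=R\cap\xi_0^\perp$.
The objects attached to $(R_H,k)$ on $\R^N$ will carry an index $H$. Set
$$
\Phi=R^+\smallsetminus R_H,\qquad\widetilde w=w/w_H,\qquad\widetilde W=W/W_H .
$$
Let $\Omega$ be an open ball centered at $\xi_0$,
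whose closure meets no hyperplane $\alpha^\perp$ with $\alpha\in\Phi$.
Then $\widetilde w$ is positive and analytic near $\overline\Omega$.
For $a\in C_c^\infty(\Omega)$, define
$$
S_a(x,x')=\int a\,e_x\,e^H_{-x'}\,dw_H .
$$

We say that $a$ is \emph{of class $(n,B)$} if
$\|\nabla^la\|_\infty\le B(Bn)^l$ for $0\le l\le n$,
where $\nabla^la$ is normed as a multilinear form.
Products of two such functions, and products with a fixed analytic function,
are of class $(n,B')$ with $B'$ independent of $n$.
Given a compact subset of an open set, there are Ehrenpreis cutoffs of class $(n,B)$,
equal to $1$ on the former and compactly supported in the latter,
with $B$ independent of $n$ \cite[Theorem 1.4.2]{H}.

\begin{lemma}\label{kernel}
If $a\in C_c^\infty(\Omega)$ is of class $(n,B)$, then
$$
|S_a(x,x')|\le\frac{B_1}{W(x)\,W_H(x')}\,
\min\Bigl\{1,\Bigl(\frac{B_1n}{d(x',Gx)}\Bigr)^{n}\Bigr\},
$$
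where $B_1$ depends only on $R,k,\Omega,B$.
In particular, for fixed $a\in C_c^\infty(\Omega)$ and every $n$,
\begin{equation}\label{decay}
|S_a(x,x')|\lesssim W(x)^{-1}W_H(x')^{-1}(1+d(x',Gx))^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
On $\Omega$, the weights $w$ and $w_H$ are comparable.
The Cauchy--Schwarz inequality and \eqref{heat}, for $G$ and for $H$, give
\begin{equation}\label{CS}
|S_a(x,x')|\lesssim\|a\|_\infty\,W(x)^{-1}W_H(x')^{-1}.
\end{equation}
For $\alpha\in R_H$, let
$$
\Delta_\alpha a(\xi)=\frac{a(\xi)-a(\sigma_\alpha\xi)}{\la\alpha,\xi\ra}
=2\int_0^1\partial_\alpha a\bigl(\xi-2t\la\alpha,\xi\ra\alpha\bigr)\,dt .
$$
This function lies in $C_c^\infty(\Omega)$, and
$\|\nabla^l\Delta_\alpha a\|_\infty\le2\|\nabla^{l+1}a\|_\infty$.
Let $\eta$ be a unit vector.
As $T_\eta e_x=i\la x,\eta\ra e_x$ and $e_x\circ\sigma_\alpha=e_{\sigma_\alpha x}$, we have
\begin{align*}
T^H_\eta(a\,e_x)=i\la x,\eta\ra\,a\,e_x+(\partial_\eta a)\,e_x
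&+\sum_{\alpha\in R^+\cap R_H}k(\alpha)\la\alpha,\eta\ra(\Delta_\alpha a)\,e_{\sigma_\alpha x}\\
&-\sum_{\alpha\in\Phi}k(\alpha)\frac{\la\alpha,\eta\ra}{\la\alpha,\xi\ra}\,a\,(e_x-e_{\sigma_\alpha x}).
\end{align*}
Integrating against $e^H_{-x'}dw_H$, we obtain
\begin{equation}\label{parts}
i\la x'-x,\eta\ra\,S_a(x,x')=\sum_{g\in G}S_{L_{\eta,g}a}(gx,x'),
\end{equation}
where each $L_{\eta,g}$ is a bounded linear combination of $\partial_\eta$, of the $\Delta_\alpha$,
and of multiplications by $\phi=\la\alpha,\cdot\ra^{-1}$, $\alpha\in\Phi$.

On $\Omega$ we have $\|\nabla^j\phi\|\le B_0^{j+1}j!$, and we may assume $B\ge2B_0$.
Put $\|a\|_m=\max_{l\le m}(Bn)^{-l}\|\nabla^la\|_\infty$.
For $m\le n$, Leibniz's rule and $\binom lj j!\le n^j$ give $\|\phi a\|_m\le2B_0\|a\|_m$.
Hence $\|L_{\eta,g}a\|_{m-1}\lesssim n\|a\|_m$ for $1\le m\le n$, uniformly in $m,n,\eta$.

Taking $\eta$ in the direction of $x'-x$ in \eqref{parts}, we get
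$$
d(x',Gx)\,|S_a(x,x')|\le\sum_{g\in G}|S_{L_{\eta,g}a}(gx,x')| .
$$
Neither $d(x',Gx)$ nor $W(x)$ changes when $x$ is replaced by $gx$.
We iterate $n$ times, choosing $\eta$ anew for each term, and conclude by \eqref{CS}.
\end{proof}

These kernels reduce $G$ to $H$.
Let $a,\theta\in C_c^\infty(\Omega)$, with $\theta=1$ on $\supp a$.
The inversion formula for $H$ gives
$\theta e_x=c_H^{-2}\int S_\theta(x,x')\,e^H_{x'}\,dw_H(x')$, and
$$
\int a\,\widetilde w\,e_{-z}\,e^H_{x'}e^H_{y'}\,dw_H
=\la\gamma^H_{x',y'},S_{a\widetilde w}(-z,-\,\cdot\,)\ra .
$$
Writing $a\,e_xe_ye_{-z}\,w=(\theta e_x)(\theta e_y)(a\widetilde w\,e_{-z})\,w_H$, we deduce that
\begin{multline}\label{reduction}
\gamma_a(x,y,z)=\frac1{c^2c_H^4}\iint S_\theta(x,x')\,S_\theta(y,y')\\
\times\la\gamma^H_{x',y'},S_{a\widetilde w}(-z,-\,\cdot\,)\ra\,dw_H(x')\,dw_H(y').
\end{multline}

The next statement holds for every reflection group.

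\begin{proposition}\label{cone}
Let $\mathcal P\subset(\R^N)^3$ be a closed $G^3$--invariant cone
whose intersection with $(\overline{\Gamma_+})^3$ is convex.
Assume that, for every $\xi_0\ne0$, it contains all $(x,y,z)$ with $z\in\supp\gamma^H_{x,y}$.
Then it contains all $(x,y,z)$ with $z\in\supp\gamma_{x,y}$.
\end{proposition}

\begin{proof}
Write $X=(x,y,z)$ and $M=N+2|k|+1$.

\emph{Step 1: one frequency shell.}
Let $a$ be of class $(n,B)$, with $n\ge2M$, and supported in $\{\frac12\le|\xi|\le2\}$.
We claim that, if $\delta=d(X,\mathcal P)>1$, then
\begin{equation}\label{shell}
|\gamma_a(X)|\le B_2\,(n+|X|)^{3M}\Bigl(\frac{B_2\,n}{\delta-1}\Bigr)^{n/2},
\end{equation}
with $B_2$ independent of $n$ and $X$.
Cover the shell by finitely many balls, each concentric with a ball $\Omega$ as above
and of one third its radius.
Using Ehrenpreis cutoffs and enlarging $B$, we may assume that \eqref{reduction} applies,
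with $\xi_0\neq0$ and with $a,\theta$ of class $(n,B)$.

Choose $\beta\in C_c^\infty(B(0,1))$ such that $b(\xi)=\int\beta(v)e^{i\la v,\xi\ra}dv$
has no zero in $\overline\Omega$.
By \eqref{piece}, the bracket in \eqref{reduction} equals
$$
\int S_{a\widetilde w/b}(-z,-z')\,\gamma^H_b(x',y',z')\,dw_H(z').
$$
The function $\gamma_b^H$ is bounded.
By \eqref{piece} and Lemma \ref{propagation}, it vanishes
unless $z'$ is within distance $1$ of $H\supp\gamma^H_{x',y'}$.
In that case our assumption implies that one of
$d(x',Gx)$, $d(y',Gy)$, $d(z',Gz)$ is at least $(\delta-1)/3$.

Apply Lemma \ref{kernel} to the three kernels, with $\omega(t)=\min\{1,(B_1n/t)^n\}$.
The product of the square roots of the three factors $\omega$ is at most $\omega((\delta-1)/3)^{1/2}$.
The remaining square roots are integrable, since
$\int\omega(d(x',Gx))^{1/2}dw_H(x')\lesssim(n+|x|)^M$.
This proves \eqref{shell}.

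\emph{Step 2: analyticity outside $\mathcal P$.}
Fix $X_0\notin\mathcal P$ and put $\delta_0=\frac12d(X_0,\mathcal P)$.
For $\varepsilon>0$ and $j\ge0$, let $n_j=\max\{\lceil2M\rceil,\lceil\varepsilon2^j\rceil\}$.
Let $\theta_j$ be a cutoff of class $(n_j,B)$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$.
Set $a_0=\theta_0$ and $a_j(\xi)=\theta_j(2^{-j}\xi)-\theta_{j-1}(2^{1-j}\xi)$ for $j\ge1$.
Then $a_j(2^j\cdot)$ is supported in the shell,
and is of class $(n_{j-1},B')$ with $B'$ independent of $j$ and $\varepsilon$.
If $\varepsilon$ is small enough, \eqref{scaling} and \eqref{shell} yield $\varepsilon'>0$ such that
$$
|\gamma_{a_j}(X)|\lesssim e^{-\varepsilon'2^j}\qquad\text{for real $X$ with }|X-X_0|\le\delta_0 .
$$
On the other hand $\gamma_{a_j}$ is entire on $\C^{3N}$, and
$|\gamma_{a_j}(X)|\lesssim2^{jM}e^{2^{j+3}|\Im X|}$ by \eqref{mu}.
Apply the two constants theorem to $\zeta\mapsto\gamma_{a_j}(X+\zeta Y)$
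on the half disc $|\zeta|<\delta_0/2$, $\Im\zeta>0$,
where $X,Y$ are real, $|X-X_0|<\delta_0/2$ and $|Y|=1$.
The harmonic measure of the arc at $\zeta=it$ tends to $0$ with $t$.
Hence $|\gamma_{a_j}|\lesssim e^{-\varepsilon'2^{j-1}}$
on a complex neighborhood of $X_0$ independent of $j$,
and $\sum_j\gamma_{a_j}$ is analytic there.

By \eqref{piece}, $\sum_j\gamma_{a_j}(x,y,z)\,dw(z)$ converges weakly to $\gamma_{x,y}$.
So there is a real analytic function $\gamma$ on the complement of $\mathcal P$
such that, for all $x,y$,
$$
\gamma_{x,y}=\gamma(x,y,z)\,dw(z)\qquad\text{on }\{z\mid(x,y,z)\notin\mathcal P\}.
$$

\emph{Step 3: continuation.}
Let $(x,y,z)\notin\mathcal P$. By convexity, there are linear forms $\ell_1,\ell_2,\ell_3$
such that $\ell_1(x_+)+\ell_2(y_+)+\ell_3(z_+)$ is positive at this point
and nonpositive on $\mathcal P$.
One of the three terms is positive.
Multiply the corresponding variable by $t\in[1,\infty)$.
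The resulting half line avoids $\mathcal P$.
It eventually enters the open set where one of $|x|,|y|,|z|$ exceeds the sum of the other two,
and there $\gamma=0$ by Theorem \ref{supporttheorem}\,(i).
By analytic continuation, $\gamma$ vanishes near $(x,y,z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{supporttheorem}\,{\rm(ii)}]
We argue by induction on $|R|$, the case $R=\emptyset$ being trivial.
Both $\gamma_{x,y}$ and $P(x,y)$ split as products,
so we may assume that $R$ is irreducible and spans $\R^N$.
For $\xi_0\ne0$, the centralizer $K_H$ of $\xi_0$ in $K$ is connected,
its Weyl group is $H$, and $|R_H|<|R|$.
Thus $\supp\gamma^H_{x,y}\subset P_H(x,y)\subset P(x,y)$, and Proposition \ref{cone} applies.
\end{proof}

\section{$L^p$ bounds for generalized translations in any dimension}\label{bounds}

\begin{theorem}\label{measure}
For every finite reflection group $G$ and every $k\ge0$, there is a constant $A=A(R,k)$
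such that each $\gamma_{x,y}$ is a measure and
$$
\int_{\R^N}|d\gamma_{x,y}|\le A\qquad\forall\,x,y\in\R^N .
$$
\end{theorem}

We shall estimate \eqref{reduction} in $L^1(dw)$.
The support theorem enters through the following counting lemma.
Until the proof of Theorem \ref{measure}, assume that $R$ is irreducible and spans $\R^N$.
Given $\xi_0\ne0$, a $G$--orbit $O\subset R$ and $s\ge0$, set
$$
m_O(x,s)=\#\{\alpha\in\Phi\cap O\mid|\la\alpha,x\ra|>s\},\qquad m=\sum\nolimits_Om_O .
$$

\begin{lemma}\label{counting}
There is a constant $B\ge2$, depending only on $R$, with the following properties.

{\rm(a)} If $\xi_0\neq0$, $z\in\supp\gamma^H_{x,y}$ and $s>0$, then for each orbit $O$
$$m_O(z,Bs)\le m_O(x,s)+m_O(y,s).$$

{\rm(b)} Every pair $(x_0,y_0)$ is of at least one of the following two kinds.
\begin{itemize}
\item \emph{Flat:} there is a union $Z$ of at most $|G|$ affine hyperplanes such that,
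for all $x,y$, the support of $\gamma_{x,y}$ lies within distance $|x-x_0|+|y-y_0|$ of $Z$.
\item \emph{Strict:} whenever $\xi_0\ne0$, $g,h\in G$, $s>0$, $|x-gx_0|\le s$, $|y-hy_0|\le s$
and $z\in\supp\gamma^H_{x,y}$, we have
$$m(z,Bs)<m(gx_0,0)+m(hy_0,0).$$
\end{itemize}
Pairs of regular points are strict.
\end{lemma}

\begin{proof}
The last assertion is clear, since $m\le|\Phi|<2|\Phi|$.

\emph{Case 1: $G$ is crystallographic.}
For (a), choose $K$ so that $O$ corresponds to its short roots
(to all its roots if $O=R$). This is possible by passing to the dual root system.
Consider the irreducible representation of $K$ whose highest weight is the highest short root.
Its nonzero weights are the short roots, each with multiplicity one.
The image of $\xi_0$ in this representation is stable under $K_H$.
On that subspace, an element of $K_H.x$ acts with singular values $|\la\alpha,x\ra|$,
$\alpha\in\Phi\cap O$, each taken twice, up to a common constant factor.
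By Theorem \ref{supporttheorem}\,(ii) for $H$, we have $z=X+Y$ with $X\in K_H.x$ and $Y\in K_H.y$.
Weyl's inequality for the singular values of a sum gives (a) with $B=2$.

For (b), fix any $K$.
The distance between two adjoint orbits equals the distance between their traces on $\R^N$.
Hence $P(x,y)$ lies within distance $|x-x_0|+|y-y_0|$ of $P(x_0,y_0)$, and likewise for $P_H$.
Suppose that $(x_0,y_0)$ is not strict.
Then, for some $\xi_0\ne0$ and $g,h\in G$, there is $z_0\in P_H(gx_0,hy_0)$ with
$$
m(z_0,0)\ge m(gx_0,0)+m(hy_0,0);
$$
just take $z_0$ within distance $2s$ of an offending point $z$.
Write $z_0=X+Y$ with $X\in K_H.gx_0$ and $Y\in K_H.hy_0$.
On $\mathfrak m=\mathfrak k_H^\perp$, the skew--symmetric operators $\ad X$, $\ad Y$ and $\ad z_0$
have ranks $2m(gx_0,0)$, $2m(hy_0,0)$ and $2m(z_0,0)$.
So the images of $\ad X$ and $\ad Y$ in $\mathfrak m$ intersect trivially,
and their kernels span $\mathfrak m$.
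If $K_X$, $K_Y$ denote the centralizers of $X$, $Y$, this means that
$\mathfrak k=\mathfrak k_X+\mathfrak k_H+\mathfrak k_Y$.
Therefore $K_XK_HK_Y$ contains a neighborhood of the identity in $K$.

For $u=u_1u_2u_3$ in this product, $X+u.Y=u_1.(X+u_2.Y)$.
As $K_H$ fixes $\xi_0$, the element $X+u_2.Y\in\mathfrak k_H$ is conjugate to a point $z\in\R^N$
with $\la z,\xi_0\ra=t$, where $t=\la gx_0+hy_0,\xi_0\ra$.
By Chevalley's theorem, the polynomial $q(z)=\prod_{g'\in G}(\la z,g'\xi_0\ra-t)$
extends to a $K$--invariant polynomial on $\mathfrak k$.
The analytic function $u\mapsto q(X+u.Y)$ vanishes near the identity, hence on $K$.
Thus $P(x_0,y_0)\subset Z=\{z\in\R^N\mid q(z)=0\}$,
and $(x_0,y_0)$ is flat by Theorem \ref{supporttheorem}\,(ii).

\emph{Case 2: $G$ is not crystallographic.}
We claim that a vector $x\ne0$ is orthogonal to fewer than half of the roots in $\Phi\cap O$.
\begin{itemize}
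\item For $I_2(n)$ with $n=5$ or $n\ge7$, we have $|\Phi\cap O|\ge3$,
and $x$ is orthogonal to at most one positive root.
\item For $H_4$, we have $O=R$ and $|\Phi|\ge45$,
and $x$ is orthogonal to at most $15$ positive roots.
\item For $H_3$, we have $O=R$, and $x$ is orthogonal to at most $5$ of the $15$ positive roots.
Moreover $|\Phi|\ge12$, unless $R_H$ is of type $I_2(5)$ and $|\Phi|=10$.
The six subsystems of that type are permuted doubly transitively and $6\cdot5>15$,
so any two of them share a root.
Hence, in this last case, $x$ is orthogonal to at most $4$ roots of $\Phi$.
\end{itemize}
By compactness, there is $\varepsilon>0$ such that $m_O(x,\varepsilon|x|)>\frac12|\Phi\cap O|$
for all $x\ne0$.
Thus (a) is trivial if both $|x|$ and $|y|$ are at least $s/\varepsilon$.
If $|x|<s/\varepsilon$, say, then $d(z,Hy)\le s/\varepsilon$
by Theorem \ref{supporttheorem}\,(i) for $H$.
Since $H$ permutes $\Phi\cap O$ up to signs,
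we get $m_O(z,Bs)\le m_O(y,s)$ for $B\ge1+1/\varepsilon$.

As for (b), the pair $(x_0,y_0)$ is strict if $x_0\neq0$ and $y_0\ne0$, by the claim.
If $x_0=0$, say, it is flat by Theorem \ref{supporttheorem}\,(i):
take one hyperplane through each point of $Gy_0$.
\end{proof}

Fix a smooth function $a$, supported in $\{\frac12\le|\xi|\le2\}$,
such that $\sum_{j\in\mathbb Z}a(2^{-j}\xi)=1$ for $\xi\ne0$.
Given $x,y$, let $\Sigma$ be the set of nonzero numbers among
$|\la\alpha,x\ra|$ and $|\la\alpha,y\ra|$, $\alpha\in R^+$. Put
$$
r=\max\bigl(\{0\}\cup(\Sigma\cap(0,1])\bigr),\qquad
r'=\min\bigl(\{\infty\}\cup(\Sigma\cap(1,\infty))\bigr).
$$

\begin{proposition}\label{dyadic}
Assume that $\kappa=\min k>0$, and that Theorem \ref{measure} holds for the stabilizer $H$
of every $\xi_0\ne0$. Then, uniformly in $x$ and $y$,
\begin{equation}\label{gain}
\int_{\supp\gamma_{x,y}}|\gamma_a(x,y,z)|\,dw(z)\lesssim r+(r')^{-\kappa}.
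\end{equation}
If $x,y$ are regular and $r=0$, the same bound holds for the integral over $\R^N$.
\end{proposition}

\begin{proof}
\emph{Step 1: a bound without gain.}
Split $a$ into finitely many fixed pieces to which \eqref{reduction} applies, and consider one of them.
By \eqref{decay}, \eqref{moderate} and the inequalities $w\le W^2$, $w_H\le W_H^2$, we have
\begin{gather}
\int|S_{a\widetilde w}(-z,-z')|\,dw(z)\lesssim\widetilde W(z'),\label{out}\\
\int|S_\theta(x,x')|\,(1+d(x',Gx))^\kappa\,\widetilde W(x')\,dw_H(x')\lesssim1 .\label{in}
\end{gather}
By \eqref{reduction} and \eqref{out}, the norm of this piece of $\gamma_a(x,y,\cdot)$ in $L^1(dw)$
is at most a constant times
\begin{equation}\label{triple}
\iint|S_\theta(x,x')|\,|S_\theta(y,y')|
\Bigl\{\int\widetilde W(z')\,|d\gamma^H_{x',y'}(z')|\Bigr\}\,dw_H(x')\,dw_H(y').
\end{equation}
Let $\nu(x,s)=\sum_Ok(O)\,m_O(x,s)$. Then
\begin{equation}\label{log}
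\log\widetilde W(x)=\int_1^\infty\nu(x,s)\,\frac{ds}s+O(1)
=\int_1^\infty\nu(x,Bs)\,\frac{ds}s+O(1).
\end{equation}
Hence Lemma \ref{counting}\,(a) gives
$\widetilde W(z')\lesssim\widetilde W(x')\widetilde W(y')$ for $z'\in\supp\gamma^H_{x',y'}$.
The measures $\gamma^H_{x',y'}$ are uniformly bounded, so \eqref{triple} and \eqref{in} yield
\begin{equation}\label{nogain}
\int_{\R^N}|\gamma_a(x,y,z)|\,dw(z)\lesssim1 .
\end{equation}

Now let $x_0$ be the orthogonal projection of $x$ on the intersection of the hyperplanes
$\alpha^\perp$ with $|\la\alpha,x\ra|\le1$, and define $y_0$ similarly.
Then $|x-x_0|+|y-y_0|\lesssim r$.

\emph{Step 2: the pair $(x_0,y_0)$ is strict.}
Then $r'<\infty$, because $(0,0)$ is not strict.
Given $x',y'$, choose $g,h\in G$ minimizing $\rho=1+|x'-gx|+|y'-hy|$.
Let $z'\in\supp\gamma^H_{x',y'}$ and $B_3\rho\le s\le r'/2$, where $B_3\ge1$ is a constant
so large that $|x'-gx_0|$ and $|y'-hy_0|$ are at most $B_3\rho$.
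If $\la\alpha,gx_0\ra\ne0$, then $|\la\alpha,gx\ra|\ge r'$,
hence $|\la\alpha,x'\ra|>r'-\rho\ge s$.
The same holds for $y$. By strictness,
$$
m(z',Bs)<m(gx_0,0)+m(hy_0,0)\le m(x',s)+m(y',s).
$$
So the inequality in Lemma \ref{counting}\,(a) is strict for at least one orbit, and
$$
\nu(z',Bs)\le\nu(x',s)+\nu(y',s)-\kappa .
$$
We use this on the interval $[B_3\rho,r'/2]$, which may be empty,
and Lemma \ref{counting}\,(a) for the other values of $s$. By \eqref{log},
$$
\widetilde W(z')\lesssim(\rho/r')^\kappa\,\widetilde W(x')\,\widetilde W(y').
$$
Together with \eqref{triple} and \eqref{in}, this gives
$\int_{\R^N}|\gamma_a(x,y,z)|\,dw(z)\lesssim(r')^{-\kappa}$.
If $x,y$ are regular and $r=0$, then $(x_0,y_0)=(x,y)$ is strict, whence the last assertion.

\emph{Step 3: the pair $(x_0,y_0)$ is flat.}
Then $\supp\gamma_{x,y}$ lies in a union of at most $|G|$ slabs of width $O(r)$.
Take $\varphi\in C_c^\infty(\R^N)$ equal to $1$ on $\supp a$,
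and form the kernel $S_\varphi$ with $\xi_0=0$, so that $H=G$. By inversion,
$$
\gamma_a(x,y,z)=\frac1{c^2}\int\gamma_a(x,y,z')\,S_\varphi(z',z)\,dw(z').
$$
By \eqref{decay} and \eqref{moderate},
$|S_\varphi(z',z)|\,w(z)\lesssim(1+d(z,Gz'))^{-N-1}$.
The Lebesgue integral of this function of $z$ over the slabs is $O(r)$, uniformly in $z'$.
By \eqref{nogain}, the left hand side of \eqref{gain} is $O(r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
We argue by induction on $|R|$, the case $R=\emptyset$ being trivial.
After discarding the roots with $k(\alpha)=0$ and splitting into factors,
we may assume that $k>0$ and that $R$ is irreducible and spans $\R^N$.
Then Proposition \ref{dyadic} applies.

Let $x,y$ be regular, and set $F_j(z)=\gamma_{a(2^{-j}\cdot)}(x,y,z)$ for $j\in\mathbb Z$.
Denote by $r_j,r_j'$ the numbers $r,r'$ attached to the pair $(2^jx,2^jy)$.
For large $j$, we have $r_j=0$ and $r_j'=2^j\min\Sigma$.
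By \eqref{scaling} and the last assertion of Proposition \ref{dyadic},
$\sum_{j\ge0}F_j$ converges in $L^1(dw)$.
The series $\sum_{j<0}F_j$ converges uniformly, since $|F_j|\lesssim2^{j(N+2|k|)}$.
Hence $\gamma_{x,y}=(\sum_jF_j)\,dw$, by \eqref{piece}.
Using \eqref{scaling} and \eqref{gain}, we obtain
\begin{align*}
\int|d\gamma_{x,y}|&\le\sum_{j\in\mathbb Z}\int_{\supp\gamma_{x,y}}|F_j|\,dw
\lesssim\sum_{j\in\mathbb Z}\bigl(r_j+(r_j')^{-\kappa}\bigr)\\
&\le\sum_{t\in\Sigma}\Bigl\{\sum_{2^jt\le1}2^jt+\sum_{2^jt>1}(2^jt)^{-\kappa}\Bigr\}
\le|R|\Bigl(2+\frac1{1-2^{-\kappa}}\Bigr).
\end{align*}
Thus $|\la\gamma_{x,y},f\ra|\le A\|f\|_\infty$ for all $f\in\Sch$ and all regular $x,y$,
with $A$ independent of $x$ and $y$.
By continuity, this inequality holds for all $x,y\in\R^N$.
\end{proof}

\begin{corollary}\label{Lp}
Let $G$ be any finite reflection group and $k\ge0$.

{\rm(i)} For all $x,y\in\R^N$ and $\xi\in\C^N$, we have the product formula
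$$
E(\xi,x)\,E(\xi,y)=\int_{\R^N}E(\xi,z)\,d\gamma_{x,y}(z).
$$

{\rm(ii)} For $1\le p\le\infty$, the translations extend to bounded operators on $L^p(dw)$, with
$$
\sup_{x\in\R^N}\|\tau_x\|_{L^p\to L^p}\le A^{2|1/p-1/2|}.
$$
\end{corollary}

\begin{proof}
(i) The measure $\gamma_{x,y}$ has compact support.
Inserting $f(z)=c^{-1}\int\D f\,e_z\,dw$ in its definition gives the formula for $\xi\in i\R^N$,
and both sides are entire in $\xi$.

(ii) Theorem \ref{measure} gives $\|\tau_xf\|_\infty\le A\|f\|_\infty$ for $f\in\Sch$.
The adjoint of $\tau_x$ on $L^2(dw)$ is $\tau_{-x}$.
So $\tau_x$ is bounded by $A$ on $L^1(dw)$, and by duality on all of $L^\infty$.
It is a contraction on $L^2(dw)$, because $|e_x|\le1$.
We conclude by interpolation.
\end{proof}

\begin{remark}
The proof of Theorem \ref{measure} also shows that $\gamma_{x,y}$ is absolutely continuous
when $k>0$, $R$ spans $\R^N$ and $x,y$ are regular.
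It does not give the best constant $A$, which is computed in \cite{AAS} for $N=1$.
Nor does it decide whether the average of $\gamma_{x,y}$ over $G^3$ is always positive.
\end{remark}

\end{document}
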